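\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=32mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\SL}{\operatorname{SL}}

\title{\bf A finitely presented torsion-free group\\ that acts on no compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider groups of homeomorphisms of surfaces and, more generally, of topological manifolds, assuming neither differentiability nor an invariant measure. In dimension two and higher, the classical obstructions to such actions come from elements of finite order. We show that a mod $2$ character with a large non-vanishing cup power can take the place of an involution. With this we construct an infinite, finitely presented, torsion-free group all of whose actions on compact manifolds and on Euclidean spaces, of any dimension, are trivial. For closed orientable surfaces of genus $g>1$ we also give explicit examples. The fundamental group of a certain flat $10$-manifold has no non-trivial action by homeomorphisms isotopic to the identity, and certain torsion-free subgroups of finite index in $\SL(n,\Z)$ act only through finite groups.
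\end{abstract}

\section{Introduction}

\subsection{Preliminaries}

Let $S$ be a closed orientable surface of genus $g>1$ and $\Homeo_0(S)$ the group of its homeomorphisms isotopic to the identity. Each $f\in\Homeo_0(S)$ has a natural lift to the Poincar\'e disk $\D$, the one commuting with the deck transformations, and this lift extends to $\partial\D$ as the identity. Addas-Zanata and Jacoia \cite{AJ} combined the natural lift with the isotopy class of $f$ relative to a finite invariant set. They proved that finitely many well placed periodic orbits force periodic orbits in every homotopy class. Much of what they obtained on rotation sets of diffeomorphisms is now known for homeomorphisms, see Guih\'eneuf \cite{Gu}.

These are restrictions on one map. Here we look for restrictions on a group of maps. The natural lift is an injective homomorphism
\begin{equation}\label{lift}
\Homeo_0(S)\longrightarrow \Homeo(\overline{\D},\partial\D)
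\end{equation}
into the group of homeomorphisms of the closed disk that fix the boundary pointwise. This group is torsion-free, and one would like to know if anything else can be said about its countable subgroups. More generally:

\begin{description}
\item[Question:] Is there a finitely generated torsion-free group with no faithful action by homeomorphisms on a given surface, or on a given compact manifold of higher dimension?
\end{description}

See \cite{Fi,LR,Na} for discussions of this problem. The closest earlier results are the following.

\begin{itemize}
\item In dimension one, orderability is an obstruction. For instance, Witte \cite{Wi} proved that subgroups of finite index in $\SL(n,\Z)$, $n\geq3$, act on the circle only through finite groups. This obstruction is lost in dimension two, because $\Homeo(\overline{\D},\partial\D)$ is not left-orderable, by a theorem of Hyde \cite{Hy}.
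\item Le Roux \cite{LR} found torsion-free groups with no \emph{free} orientation-preserving action on the plane.
\item There are groups with no non-trivial action on any compact manifold, but the proofs rely on their finite subgroups, through Smith theory or the theorem of Mann and Su \cite{MS}. See \cite{FS,We}, and \cite{AB,BV} for related uses of torsion.
\item For torsion-free lattices there are strong results that require differentiability: those of Polterovich \cite{Po}, Franks and Handel \cite{FH} and Wang \cite{Wa} on surfaces with an invariant measure, and those of Brown, Fisher and Hurtado \cite{BFH} in all dimensions.
\end{itemize}

As far as we know, the question was open for every connected manifold of dimension at least two.

\subsection{Characters and exchanged pairs}

A \emph{character} of a group $L$ is a homomorphism $w:L\to\Z/2$. We regard it as a class in $H^1(L;\Z/2)$, and $w^n$ denotes its $n$-th cup power.

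\begin{description}
\item[Definition (Exchanged pair):] Let $L$ act on a space $M$ and let $w$ be a character of $L$. Two homeomorphisms $k,k'$ of $M$ are \emph{exchanged along $w$} if conjugation by $h\in L$ fixes both of them when $w(h)=0$, and interchanges them when $w(h)=1$.
\end{description}

The simplest example is a homeomorphism $k$ and its conjugate by an involution. In that case $L=\Z/2$ and no power of $w$ vanishes.

\subsection{Main motivation}

Theorems of Borsuk--Ulam type use an involution only through the non-vanishing of the powers of $w$, as in the work of Yang \cite{Ya}. It has been known since Kan and Thurston \cite{KT} that torsion-free groups can imitate the cohomology of finite groups. So it is natural to replace the involution by a torsion-free group with a character that has a large non-vanishing power. There are three difficulties:

\begin{itemize}
\item the kernel of $w$ does not act trivially, so characteristic classes of the action could cancel the powers of $w$;
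\item the fixed set may be an arbitrary closed set, so no local model is available near it;
\item what one gets from such a theorem is a fixed point, which is not yet a contradiction.
\end{itemize}

We remove the first two by placing everything inside acyclic groups. For the third, we use one coincidence theorem twice. Applied to a single point, it shows that a certain finitely generated subgroup has no more fixed points than a much larger group. Applied to the complement of their common fixed set, it produces one more fixed point of the subgroup. So that complement is empty. The circular pattern of this argument is reminiscent of Witte's proof.

\subsection{Precise statements of the main results}

All actions are by homeomorphisms. Manifolds are topological, Hausdorff and second countable.

\begin{theorem}\label{main}
There exists an infinite, finitely presented, torsion-free group $G$ with the following property. Suppose $G$ acts on a manifold $M$ of any dimension, with or without boundary. If $H_*(M;\Z/2)$ is finite-dimensional, or if $G$ acts trivially on it, then $G$ acts trivially on $M$.
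\end{theorem}

\begin{corollary}
Every action of $G$ on a compact manifold or on $\R^d$ is trivial.
\end{corollary}

\begin{description}
\item[Remark:] Some hypothesis on the homology is necessary, since every countable group is the deck group of a connected surface.
\end{description}

A torsion-free group is \emph{existentially closed} if it contains a solution of every finite system of equations and inequations over it that can be solved in some larger torsion-free group.

\begin{corollary}\label{ec}
Every action of an existentially closed torsion-free group on a compact manifold is trivial.
\end{corollary}

The presentation of $G$ comes from Higman's embedding theorem, and we do not write it down. For surfaces there is a small explicit example, which is even virtually abelian.

\begin{theorem}\label{flat}
There exists a closed flat manifold of dimension $10$ whose fundamental group $\Lambda$ has no non-trivial homomorphism to $\Homeo(\overline{\D},\partial\D)$. In particular, $\Lambda$ has no non-trivial homomorphism to $\Homeo_0(S)$, for any closed orientable surface $S$ of genus $g>1$.
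\end{theorem}

\begin{theorem}\label{lattice}
Given $g>1$, for every sufficiently large $n$ there is a torsion-free subgroup $\Gamma$ of finite index in $\SL(n,\Z)$ such that every action of $\Gamma$ on a closed orientable surface of genus between $2$ and $g$ has finite image.
\end{theorem}

\begin{description}
\item[Remark:] The lattice in theorem \ref{lattice} is specially chosen. The topological version of Zimmer's conjecture predicts the same conclusion for all subgroups of finite index, and we do not prove that.
\end{description}

\section{Some background, auxiliary results and their proofs}

From now on, homology and cohomology have coefficients in $\Z/2$, and all groups are discrete. We write $H_c^*$ for Alexander--Spanier cohomology with compact supports. If $Z$ is closed in a locally compact space $Y$, there is an exact sequence
\begin{equation}\label{exact}
\cdots\to H_c^{i-1}(Z)\to H_c^i(Y\setminus Z)\to H_c^i(Y)\to H_c^i(Z)\to\cdots
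\end{equation}
If $Y$ is a $d$-manifold without boundary, Poincar\'e duality gives $H_c^i(Y)\cong H_{d-i}(Y)$. The sequence and the duality are natural under homeomorphisms, and the duality is compatible with inclusions of open subsets.

We will also use that HNN extensions and amalgamated products of torsion-free groups are torsion-free and contain the original groups \cite[chapter IV]{LS}.

\subsection{Acyclic groups}

A group is \emph{acyclic} if it has the integral homology of a point. Such a group is perfect, and it also has the mod $2$ homology of a point. We need two sources of acyclic groups.

The first is Mather's theorem \cite{Mat}: the group $\Homeo_c(\R^d)$ of compactly supported homeomorphisms of $\R^d$ is acyclic.

The second is due to Baumslag, Dyer and Heller. A group is \emph{mitotic} if, for each finitely generated subgroup $K$, it has elements $s,t$ such that $sKs^{-1}$ commutes with $K$ and $tkt^{-1}=k\,sks^{-1}$ for all $k\in K$. Mitotic groups are acyclic \cite[theorem 4.2]{BDH}. Any group $K$ embeds, as $K\times1$, in the double HNN extension
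$$
m(K)=\langle\, K\times K,\ s,\ t \mid s(k,1)s^{-1}=(1,k),\ \ t(k,1)t^{-1}=(k,k)\ \text{ for } k\in K\,\rangle ,
$$
which is torsion-free if $K$ is.

\begin{lemma}\label{nofinite}
A mitotic group has no non-trivial finite quotient.
\end{lemma}

\begin{proof}
Given a finite quotient, choose a finitely generated subgroup $K$ that maps onto it. Then $sKs^{-1}$ also maps onto it and commutes with $K$. So the quotient is abelian, and it is trivial because the group is perfect.
\end{proof}

If $L$ acts on a space $X$, let $X_L=(EL\times X)/L$ be the Borel construction. It is a bundle over $BL$ with fibre $X$. A class in $H^*(L)$ and its pull-back to $X_L$ will be denoted by the same letter.

\begin{lemma}\label{split}
Let $A$ be an acyclic group that acts on a non-empty space $X$, trivially on $H_*(X)$. Then:
\begin{enumerate}
\item the inclusion of a fibre $X\to X_A$ induces isomorphisms in homology and cohomology;
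\item for every subgroup $L\subset A$, the map $H^*(L)\to H^*(X_L)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
The Serre spectral sequence of $X_A\to BA$ has $E^2_{pq}=H_p(A)\otimes H_q(X)$, which vanishes for $p>0$. This gives the first item.

The natural map $X_L\to BL\times X_A$ is a map of bundles over $BL$. By the first item it is a homology isomorphism on the fibres, hence also on the total spaces. Since $H^*(L)$ injects in $H^*(BL\times X_A)$, it injects in $H^*(X_L)$.
\end{proof}

\begin{lemma}\label{complement}
Let $A$ be a perfect group.
\begin{enumerate}
\item If $V'\to V\to V''$ is an exact sequence of $A$-modules and $A$ acts trivially on $V'$ and $V''$, then it acts trivially on $V$.
\item Suppose $A$ acts on a manifold $Y$ without boundary and preserves a closed set $Z$. If $A$ acts trivially on $H_*(Y)$ and on $H_c^*(Z)$, then it acts trivially on $H_*(Y\setminus Z)$.
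\end{enumerate}
\end{lemma}

\begin{proof}
Let $V_0$ be the image of $V'$ in $V$. The map $a\mapsto a-\mathrm{Id}$ is a homomorphism from $A$ to the abelian group $\operatorname{Hom}(V/V_0,V_0)$, so it vanishes. The second item follows from the first, sequence (\ref{exact}) and Poincar\'e duality.
\end{proof}

\subsection{Torsion-free groups with large powers of a character}

Let $\mathcal{A}_n$ be the group of affine maps $x\mapsto Dx+u$ of $\R^n$, where $D$ is diagonal with entries $\pm1$ and $u\in\frac12\Z^n$. The formula $w_n=2u_n \bmod 2$ defines a character of $\mathcal{A}_n$.

For $1\leq i\leq n$, let $a_i\in\mathcal{A}_n$ add $1/2$ to $x_i$, change the sign of $x_{i+1}$ if $i<n$, and preserve the other coordinates. Define
$$
B_n=\langle a_1,\dots,a_n\rangle\subset\mathcal{A}_n .
$$
The squares of the $a_i$ generate the group $\Z^n$ of integer translations, and $w_n$ vanishes on it. The quotients $\R^n/B_n$ are among the real Bott manifolds \cite{KM}. The next fact is well known, and we include a proof.

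\begin{lemma}\label{bott}
The group $B_n$ acts freely on $\R^n$, and $F_n=\R^n/B_n$ is a closed flat manifold. In particular $B_n$ is torsion-free. Moreover, $w_n^n\neq0$ in $H^n(B_n)=H^n(F_n)$.
\end{lemma}

\begin{proof}
The case $n=1$ is clear, so let $n>1$. Forgetting $x_n$ maps $B_n$ onto $B_{n-1}$. An element of $B_n$ reverses the direction of $x_n$ exactly when $w_{n-1}$ is non-zero on its image, as one checks on the generators. So the kernel is $\langle a_n\rangle$, and by induction the action is free and cocompact.

The hyperplanes $x_n\in\frac14+\frac12\Z$ are permuted transitively by $B_n$ and project to a closed hypersurface $\Sigma\subset F_n$. The segment from $0$ to its image $u$ under an element of $B_n$ crosses $|2u_n|$ of them. Hence $\Sigma$ is Poincar\'e dual to $w_n$.

The stabilizer of $\{x_n=\frac14\}$ maps isomorphically onto $B_{n-1}$, so $\Sigma\cong F_{n-1}$. An element of this stabilizer acts on the last coordinate either as the identity or as $x_n\mapsto\frac12-x_n$. Thus $w_n$ restricts to $w_{n-1}$ on $\Sigma$, and
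$$
\langle w_n^n,[F_n]\rangle=\langle w_{n-1}^{n-1},[F_{n-1}]\rangle=1. \qedhere
$$
\end{proof}

\subsection{A coincidence theorem}

For a $d$-manifold $M$ without boundary, let
$$
C=\{(x,y)\in M\times M: x\neq y\},
$$
and let $\overline{C}$ be its quotient by the involution that interchanges the coordinates. Fix an integer $N\geq1$ such that $H^N(\overline{C})=0$. As $\overline{C}$ is a $2d$-manifold, one can always take $N=2d+1$. If $M=\R^2$, then $\overline{C}$ has the homotopy type of a circle, and one can take $N=2$.

\begin{proposition}\label{coincidence}
Let $E$ be an acyclic group that acts on $M$, trivially on $H_*(M)$. Let $L$ be a group acting on $M$ through a homomorphism $L\to E$, let $w$ be a character of $L$, and let $X\subset M$ be an $L$-invariant set. Suppose that $(k_1,k_1'),\dots,(k_r,k_r')$ are pairs of homeomorphisms of $M$ exchanged along $w$, and that
$$
w^{rN}\neq0\quad\text{in }H^*(X_L).
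$$
Then there exists $x\in X$ such that $k_j(x)=k_j'(x)$ for all $1\leq j\leq r$.
\end{proposition}

\begin{proof}
The group $E$ acts trivially on $H_*(M\times M)$, by the K\"unneth formula. It also acts trivially on $H_c^*$ of the diagonal, by Poincar\'e duality. So lemma \ref{complement} shows that it acts trivially on $H_*(C)$. The transfer sequence of the double cover $C\to\overline{C}$ contains the exact pieces
$$
H_i(C)\to H_i(\overline{C})\to H_{i-1}(\overline{C}).
$$
By induction on $i$ and lemma \ref{complement}, $E$ acts trivially on $H_*(\overline{C})$. Lemma \ref{split} now gives $H^N(\overline{C}_E)=0$. If $v\in H^1(\overline{C}_E)$ is the class of the double cover $C_E\to\overline{C}_E$, we conclude that $v^N=0$.

Let $X^j=\{x\in X: k_j(x)\neq k_j'(x)\}$, an open subset of $X$, and define
$$
\Phi_j:X^j\to C,\qquad \Phi_j(x)=(k_j(x),k_j'(x)).
$$
For $h\in L$, the definition of an exchanged pair gives
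$$
(k_jhx,\,k_j'hx)=
\begin{cases}
(hk_jx,\,hk_j'x) & \text{if } w(h)=0,\\
(hk_j'x,\,hk_jx) & \text{if } w(h)=1.
\end{cases}
$$
So $X^j$ is $L$-invariant, and $\Phi_j$ induces an equivariant map $X^j\to\overline{C}$ and a map $(X^j)_L\to\overline{C}_E$. The lift $\Phi_j$ trivializes the pull-back of $C\to\overline{C}$ to $X^j$, and the formula above says that $h$ interchanges the two sheets exactly when $w(h)=1$. Hence $v$ pulls back to $w$, and $w^N=0$ on $(X^j)_L$.

If the conclusion fails, the $r$ open sets $(X^j)_L$ cover $X_L$. The class $w^N$ comes from $H^N(X_L,(X^j)_L)$ for each $j$. So $w^{rN}$ comes from $H^{rN}(X_L,X_L)=0$, a contradiction.
\end{proof}

The following observation turns coincidences into fixed points.

\begin{lemma}\label{commutator}
Let $K\times K$ act on a set. Write $k$ for $(k,1)$ and $k'$ for $(1,k)$. If $kx=k'x$ for $k=a$, $k=b$ and $k=ab$, then $a^{-1}b^{-1}ab$ fixes $x$.
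\end{lemma}

\begin{proof}
We have $abx=a'b'x=a'bx=ba'x=bax$.
\end{proof}

\subsection{Two lemmas for the disk}

This subsection is only needed for theorems \ref{flat} and \ref{lattice}. The first lemma is a cohomological analog of Newman's theorem on periodic homeomorphisms.

\begin{lemma}\label{interior}
Let $B_n$ act on $\R^2$. Let $Z\neq\R^2$ be a closed set with non-empty interior that is fixed pointwise, and let $W=\R^2\setminus Z$. Then $w_n^n\neq0$ in $H^n(W_{B_n})$.
\end{lemma}

\begin{proof}
Take $F_n$ as the classifying space of $B_n$. Then $Y=(\R^2)_{B_n}$ is an $(n+2)$-manifold. It contains $F_n\times Z$ as a closed subset, with complement $W_{B_n}$. Choose an open disk $U\subset Z$ and a point $z\in U$. In the open subset $F_n\times U$ of $Y$, the cycle $F_n\times\{z\}$ is dual to $1\times\upsilon$, where $\upsilon$ generates $H_c^2(U)$.

Let $\xi\in H_c^2(Y)$ be the extension of $1\times\upsilon$ by zero. Its restriction to $F_n\times Z$ is $1\times\upsilon'$, where $\upsilon'$ is the image of $\upsilon$ in $H_c^2(Z)$. But $H_c^2(Z)=0$ by (\ref{exact}), because $H_c^2(W)\to H_c^2(\R^2)$ is onto and $H_c^3(W)=0$. So $\xi$ comes from $H_c^2(W_{B_n})$.

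By duality, $F_n\times\{z\}$ is homologous in $Y$ to a cycle contained in $W_{B_n}$. This cycle projects to $[F_n]$, so $w_n^n$ takes the value $1$ on it, by lemma \ref{bott}.
\end{proof}

\begin{lemma}\label{braid}
Let $L$ be a finitely generated virtually abelian group with finite abelianization, acting on $\overline{\D}$ as the identity on $\partial\D$. Then every point with a finite $L$-orbit is fixed by $L$.
\end{lemma}

\begin{proof}
Take a finite orbit in $\D$. Isotopy classes relative to this orbit and to $\partial\D$ define a homomorphism from $L$ to a braid group. Braid groups are left-orderable \cite{De}, and every non-trivial finitely generated amenable left-orderable group maps onto $\Z$ \cite{Mo}. So the homomorphism is trivial, and in particular $L$ permutes the orbit trivially.
\end{proof}

\section{Proof of theorem \ref{main}}

We first build a countable group containing a subgroup that always acts trivially. Then we pass to a finite presentation.

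\subsection{A countable group}

Let $B=B_1*B_2*B_3*\cdots$, and let $w$ be the character of $B$ that restricts to $w_n$ on each $B_n$. By lemma \ref{bott}, $B$ is torsion-free and $w^n\neq0$ for all $n$. For any group $K$, define
$$
K\wr B=(K\times K)\rtimes B,
$$
where $h\in B$ interchanges the two factors if $w(h)=1$ and acts trivially if $w(h)=0$. We call this copy of $B$ the \emph{top group}, and we identify $K$ with $K\times1$. If $K$ is torsion-free, so is $K\wr B$. In any action of $K\wr B$, the top group exchanges $(k,1)$ and $(1,k)$ along $w$.

Now define
$$
A_0=B,\qquad A_{i+1}=m(A_i\wr B),\qquad A=\bigcup_{i\geq0}A_i .
$$
The group $A$ is torsion-free and mitotic. So it is acyclic and, in particular, perfect.

Next consider $A\wr B$. Let $\Delta=\{(k,k):k\in A\}$, a copy of $A$ that commutes with the top group. There are two distinguished copies of $B$ in $A\wr B$: the top group $B^{\rm top}$, and the copy $B^{\Delta}\subset\Delta$ of $A_0$. Together they generate $B^{\rm top}\times B^{\Delta}$. Let $E_0$ be the HNN extension of $A\wr B$ along the automorphism of this subgroup that interchanges its two factors. Its stable letter $\tau$ satisfies
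\begin{equation}\label{tau}
\tau B_n^{\rm top}\tau^{-1}=B_n^{\Delta},\qquad \tau B^{\Delta}\tau^{-1}=B^{\rm top},
\end{equation}
where $B_n^{\rm top}$ and $B_n^\Delta$ are the corresponding copies of $B_n$. Finally, let
$$
E_{i+1}=m(E_i),\qquad E=\bigcup_{i\geq0}E_i .
$$
Again, $E$ is torsion-free and mitotic.

\begin{proposition}\label{countable}
If $E$ acts on a manifold $M$, trivially on $H_*(M)$, then $\Delta$ acts trivially on $M$.
\end{proposition}

\begin{proof}
The interior of $M$ is invariant and dense, and it has the same homology as $M$. So we may assume that $M$ has no boundary. Let $N=2\dim M+1$.

\medskip
\emph{Step 1: $\Fix(B_N^{\Delta})=\Fix(\Delta)$.}

Suppose $x$ is fixed by $B_N^{\rm top}$, and let $k\in A$. Apply proposition \ref{coincidence} with $L=B_N^{\rm top}$, $X=\{x\}$, $r=1$ and the pair $(k,1),(1,k)$. Here $X_L$ is a classifying space of $B_N$, on which $w_N^N\neq0$. We obtain
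$$
(k,1)x=(1,k)x\quad\text{for all }k\in A.
$$
Since $A$ is perfect, lemma \ref{commutator} shows that $A\times1$ fixes $x$. Then $1\times A$ fixes $x$ too. So
\begin{equation}\label{inclusion}
\Fix(B_N^{\rm top})\subset\Fix(\Delta)\subset\Fix(B^{\Delta}).
\end{equation}
Applying $\tau$ to the two ends of (\ref{inclusion}) and using (\ref{tau}), we get $\Fix(B_N^\Delta)\subset\Fix(B^{\rm top})$. Therefore
$$
\Fix(B_N^{\Delta})\subset\Fix(B^{\rm top})\subset\Fix(B_N^{\rm top})\subset\Fix(\Delta).
$$
The opposite inclusion holds because $B_N^\Delta\subset\Delta$.

\medskip
\emph{Step 2: if $W=M\setminus\Fix(\Delta)$ is non-empty, then $B_N^\Delta$ has a fixed point in $W$.}

In this step we identify $\Delta$ with $A$, so that $B_N^\Delta$ is the subgroup $B_N$ of $A_0$. The group $A$ fixes $\Fix(A)$ pointwise, so it acts trivially on $H_c^*(\Fix(A))$. By lemma \ref{complement}, it acts trivially on $H_*(W)$.

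Write each of the finitely many generators of $B_N$ as a product of commutators $a^{-1}b^{-1}ab$ in $A$. Let $k_1,\dots,k_r$ list all the elements $a$, $b$ and $ab$ arising from these commutators, and choose $i$ such that they all lie in $A_i$. Let $L$ be the top group of $A_i\wr B\subset A$. It exchanges $k_j=(k_j,1)$ and $k_j'=(1,k_j)$ along $w$.

We have $w^{rN}\neq0$ in $H^*(L)$. By lemma \ref{split}, applied to the action of $A$ on $W$, this class is also non-zero in $H^*(W_L)$. Proposition \ref{coincidence} gives $x\in W$ with $k_jx=k_j'x$ for all $j$. By lemma \ref{commutator}, all the chosen commutators fix $x$, and so does $B_N$.

\medskip
The two steps together show that $W$ is empty.
\end{proof}

\subsection{A finite presentation}

The group $B$ has a recursive presentation on countably many generators. Each operation above transforms such a presentation into another one by an explicit rule, so $E$ is recursively presented. Every recursively presented torsion-free group embeds in a finitely presented torsion-free group. This is the torsion-free form of Higman's embedding theorem, see \cite{Ch}. Choose a finitely presented torsion-free group $G_0\supset E$, with non-trivial generators $x_1,\dots,x_q$.

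It remains to enlarge $G_0$ so that copies of $\Delta$ generate it normally. We do this by standard HNN extensions and amalgams. Since $B$ contains $\Z*\Z$, the group $\Delta$ contains a free subgroup with a basis $y_0,y_1,\dots,y_q$. Define
$$
G_1=\langle\, G_0,\ t_1,\dots,t_q \mid t_iy_0t_i^{-1}=x_i,\ 1\leq i\leq q\,\rangle .
$$
There is a homomorphism from $G_1$ onto the free group on the $t_i$ that kills $G_0$. So the $t_i$ freely generate a subgroup $T$, and $T\cap G_0$ is trivial. We can therefore form the HNN extension
$$
G_2=\langle\, G_1,\ s \mid st_is^{-1}=y_i,\ 1\leq i\leq q\,\rangle .
$$
No non-trivial power of $y_0$ lies in $T$ or in $\langle y_1,\dots,y_q\rangle$. By Britton's lemma, $s$ and $y_0$ freely generate a subgroup of $G_2$.

Take a second copy $G_2'$, and let $G$ be the amalgamated product of $G_2$ and $G_2'$ with the identifications
$$
s=y_0',\qquad y_0=s'.
$$
The group $G$ is finitely presented and torsion-free. It is infinite, because it contains $E$.

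Suppose $G$ acts on $M$ as in the statement. Both copies $E$ and $E'$ act trivially on $H_*(M)$, either by hypothesis or, if $H_*(M)$ is finite-dimensional, by lemma \ref{nofinite}. By proposition \ref{countable}, all the $y_i$ and $y_i'$ act trivially on $M$. Each of the generators $x_i$, $t_i$, $s$, $x_i'$, $t_i'$, $s'$ is conjugate to one of these elements. So $G$ acts trivially. \qed

\begin{proof}[Proof of corollary \ref{ec}]
Let $\mathcal{E}$ be existentially closed. The relations of $G$, together with the inequation $y_0\neq1$, can be solved in $\mathcal{E}\times G$, and hence in $\mathcal{E}$. So there is a non-trivial homomorphism $G\to\mathcal{E}$. By theorem \ref{main}, in any action of $\mathcal{E}$ on a compact manifold some non-trivial element acts trivially. Any two non-trivial elements of $\mathcal{E}$ are conjugate in an HNN extension, hence in $\mathcal{E}$. So the whole action is trivial.
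\end{proof}

\section{Proof of theorem \ref{flat}}

\subsection{The flat manifold}

Let $P\subset\mathcal{A}_3$ be the Hantzsche--Wendt group, which also appears in \cite{LR}. It is generated by
$$
(x,y,z)\mapsto(x+\tfrac12,\,-y,\,-z)\quad\text{and}\quad(x,y,z)\mapsto(-x,\,y+\tfrac12,\,-z+\tfrac12).
$$
It is torsion-free, its translation subgroup is $\Z^3$, and each coordinate direction is reversed by some element. Let $\psi$ be the character of $P$ that records whether the first direction is reversed. Write $w$ for the character $w_6$ of $B_6$.

Conjugation by $-I$ sends $x\mapsto Dx+u$ to $x\mapsto Dx-u$, and these two maps differ by an integer translation. So $-I$ normalizes $P$ and $B_6$, and it preserves $\psi$ and $w$.

Let $\rho_0(t)=-t$ and $\rho_1(t)=\frac12-t$. For $p\in P$ and $b\in B_6$, define affine maps of $\R^3\times\R^6\times\R$ by
$$
\widehat{p}=\big(\,p,\ (-I)^{\psi(p)},\ \rho_0^{\psi(p)}\big),\qquad
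\widehat{b}=\big((-I)^{w(b)},\ b,\ \rho_1^{w(b)}\big).
$$
These formulas define embeddings of $P$ and $B_6$ in $\mathcal{A}_{10}$, with images $\widehat{P}$ and $\widehat{B}$. Let $\Lambda$ be the group generated by $\widehat P$ and $\widehat B$, and let $V\subset\Lambda$ be its subgroup of translations, which has finite index.

\begin{lemma}\label{Lambda}
The group $\Lambda$ is the fundamental group of a closed flat $10$-manifold. The elements $v^{-1}\widehat{p}\,v\,\widehat{p}^{\,-1}$, with $v\in V$ and $p\in P$, generate a subgroup of finite index in $\Lambda$. Both $P$ and $\Lambda$ have finite abelianization.
\end{lemma}

\begin{proof}
The group $\Lambda$ is discrete. It contains the integer translations of the first two factors. If $\psi(p)=w(b)=1$, then $(\widehat{p}\,\widehat{b})^2$ is a translation with non-zero last coordinate. So $\Lambda$ is cocompact.

Let us show that it is torsion-free. Write $\lambda=(\lambda_1,\lambda_2,\lambda_3)\in\Lambda$ as a word in $\widehat{P}$ and $\widehat{B}$. Let $i\in\Z/2$ be the sum of $\psi$ over its letters from $\widehat{P}$, and $j\in\Z/2$ the sum of $w$ over its letters from $\widehat{B}$. Then
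$$
\lambda_1=p\,(-I)^j\ \text{ with }\ \psi(p)=i,\qquad \lambda_2=b\,(-I)^i\ \text{ with }\ w(b)=j,
$$
for some $p\in P$ and $b\in B_6$. Also $\lambda_3(t)=(-1)^{i+j}t+u$, with $u\in\frac j2+\Z$.

Suppose that $\lambda$ has finite order. We cannot have $i=j=1$, because then $\lambda_3$ would be a non-trivial translation. If $j=0$, then $\lambda_1=p$ is trivial, so $i=0$. Likewise, if $i=0$ then $j=0$. So $i=j=0$. The three components of $\lambda$ now lie in the torsion-free groups $P$, $B_6$ and $\Z$, and $\lambda$ is trivial. This proves the first assertion.

Each of the ten coordinate directions is reversed by some element of $\widehat{P}$. Since $V$ spans $\R^{10}$, so do the translations $v^{-1}\widehat{p}\,v\,\widehat{p}^{\,-1}$. This proves the second assertion and shows that $\Lambda$ has finite abelianization. The same argument in $\R^3$ applies to $P$.
\end{proof}

\subsection{End of the proof}

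Suppose that $\Lambda$ acts non-trivially on $\overline{\D}$, as the identity on $\partial\D$. Extending by the identity, we get a homomorphism from $\Lambda$ to the acyclic group $\Homeo_c(\R^2)$. The closed set $Z=\Fix(\Lambda)$ has non-empty interior, and $W=\R^2\setminus Z$ is a non-empty subset of $\D$.

Let $k_1,k_2,k_3\in\widehat{P}$ be the unit translations of the factor $\R^3$. The group $\widehat{B}$ exchanges $k_j$ and $k_j^{-1}$ along $w$. By lemma \ref{interior}, $w^6\neq0$ in $H^*(W_{\widehat{B}})$. So proposition \ref{coincidence}, with $N=2$ and $r=3$, gives a point $x\in W$ that is fixed by $k_1^2$, $k_2^2$ and $k_3^2$. These three elements generate a subgroup of finite index in $\widehat{P}$. Thus the $\widehat{P}$-orbit of $x$ is finite, and by lemma \ref{braid}, $\widehat{P}$ fixes $x$.

Now take $v\in V$. For $p\in P$ we have
$$
\widehat{p}\,(vx)=(\widehat{p}\,v\,\widehat{p}^{\,-1})\,x ,
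$$
and $v$ has only finitely many conjugates. So the $\widehat{P}$-orbit of $vx$ is finite. By lemma \ref{braid} again, $\widehat{P}$ fixes $vx$. This means that every element $v^{-1}\widehat{p}\,v\,\widehat{p}^{\,-1}$ fixes $x$.

By lemma \ref{Lambda}, the $\Lambda$-orbit of $x$ is finite. A third application of lemma \ref{braid} shows that $\Lambda$ fixes $x$, contradicting $x\in W$.

The statement about $\Homeo_0(S)$ follows from the embedding (\ref{lift}). \qed

\section{Proof of theorem \ref{lattice}}

Let $c=168(g-1)$, let $r$ be the number of elements in a generating set of $\Lambda$, and put $s=c^{r+1}$ and $\ell=10s$. After rescaling by $2$, the product $\Lambda^s$ is a torsion-free group of maps $x\mapsto Dx+u$ of $\R^\ell$, with $D$ diagonal with entries $\pm1$ and $u\in\Z^\ell$. Denote its translation subgroup by $V$. For $n\geq\ell+2$, embed $\Lambda^s$ in $\SL(n,\Z)$ by the block diagonal matrices with blocks
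$$
\begin{pmatrix}D&u\\0&1\end{pmatrix},\qquad \det D,\qquad I_{n-\ell-2}.
$$
Let $\Gamma(q)$ be the principal congruence subgroup of level $q$, which is torsion-free for $q\geq3$. Define
$$
\Gamma=\Lambda^s\cdot\Gamma(q),
$$
where $q\geq8$ is a power of $2$.

\medskip
\emph{If $q$ is large enough, $\Gamma$ is torsion-free.} General statements of this kind are due to McReynolds \cite{McR}, but here there is a direct argument.

Fix a linear part $D\neq I$ of $\Lambda^s$, and let $\lambda=(D,u)\in\Lambda^s$. Then $\lambda^2$ is the translation by $(D+I)u\in V$. The class $\theta_D$ of this vector in $\Z^\ell/(D+I)V$ depends only on $D$. It is non-zero, because otherwise $(D,u-v)$ would be an involution for some $v\in V$. Moreover $2\theta_D=0$, since $2(D+I)u=(D+I)^2u\in(D+I)V$. In a finitely generated abelian group, an element of order two is not divisible by arbitrarily large powers of $2$. So we can choose $q$ such that none of the finitely many classes $\theta_D$ is divisible by $q$.

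The quotient $\Gamma/\Gamma(q)$ is a $2$-group. Hence, if $\Gamma$ has torsion, it contains an involution $\gamma$. Let $\gamma$ be congruent modulo $q$ to $(D,u)\in\Lambda^s$. Then $(D+I)u\equiv0 \pmod q$, so $D=I$ by the choice of $q$. It follows that $u\equiv0\pmod{q/2}$ and $\gamma\in\Gamma(q/2)$. This is impossible, as $q/2\geq4$.

\medskip
\emph{Actions of $\Gamma$ have finite image.} Let $\Gamma$ act on a closed orientable surface $S$ of genus between $2$ and $g$. Every homomorphism from a subgroup of finite index in $\SL(n,\Z)$, $n\geq3$, to the mapping class group of $S$ has finite image \cite{FM}. So the image $\Phi$ of $\Gamma$ in $\Homeo(S)/\Homeo_0(S)$ is finite. By Nielsen realization \cite{Ke} and Hurwitz's bound, $|\Phi|\leq c$.

The factors of $\Lambda^s$ give $s=c^{r+1}$ homomorphisms $\Lambda\to\Phi$, and at most $c^r$ of them are distinct. So there are $|\Phi|$ factors that give the same homomorphism $\varphi$. Embed $\Lambda$ diagonally in these factors. An element $\lambda$ of this copy of $\Lambda$ is sent to $\varphi(\lambda)^{|\Phi|}=1$. Thus the copy acts by homeomorphisms isotopic to the identity, and by theorem \ref{flat} it acts trivially.

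The kernel of the action is therefore infinite. Every infinite normal subgroup of $\Gamma$ has finite index, by Margulis's normal subgroup theorem \cite{Mar}. So the action has finite image. \qed

\end{document}
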